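# The duality defect conjecture and the sharp bound for the dual defect

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Landman's duality defect conjecture: the dual of a smooth nonlinear variety $X^n\subset\mathbb P^N$ with $n>2N/3$ is a hypersurface. We also prove that every smooth variety of dual defect at least $5$ is a scroll, and that a manifold with local quadratic entry locus has secant defect at most $8$ unless it is a quadric. All three bounds are sharp.

## 1. Introduction

We work over $\mathbb C$, and varieties are irreducible. Let $X\subsetneq\mathbb P^N$ be a smooth projective variety of dimension $n$ and codimension $c$, with dual variety $X^*$. Its *dual defect* is $k=N-1-\dim X^*$. For nonlinear $X$, this number does not change when $\mathbb P^N$ is replaced by the span of $X$.

### The duality defect conjecture

This conjecture, attributed to Landman (1974; see [Jo]), says that $k=0$ if $X$ is nonlinear and $n>2c$. It would follow from Hartshorne's conjecture on complete intersections.

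It was proved for $c=2$ by Ein [E1] and by Holme–Schneider, and for $c=3$ with $N$ odd by Jorgenson [Jo]. The best previous result is due to Fedorov [Fe] (November 2026). He proved that $k>0$ implies $k\ge n-2c+2$, and established the conjecture when $n\ge 3c-2$ or $c\le5$. He also classified the smooth varieties with smooth dual. The range $2c<n<3c-2$ remained open for every $c\geq 6$.

**Theorem A.** *If $X\subset\mathbb P^N$ is smooth and nonlinear and $\dim X>2N/3$, then $X^*$ is a hypersurface.*

The Grassmannian $\mathrm{Gr}(2,5)\subset\mathbb P^9$ and the spinor tenfold $S_{10}\subset\mathbb P^{15}$ show that the bound is sharp. Theorem A removes the hypothesis $n\le 2N/3$ from Ein's classification [E1, Theorem 4.5], with no smoothness assumption on $X^*$.

**Corollary.** *A smooth nondegenerate variety with $\dim X^*=\dim X$ is a hypersurface, a Segre variety $\mathbb P^1\times\mathbb P^{n-1}$, $\mathrm{Gr}(2,5)$, or $S_{10}$.*

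### The size of the dual defect

A *scroll* is a projective bundle with linearly embedded fibres; the base may be a point. Scrolls can have arbitrarily large defect. For other varieties with $k>0$, Ein [E2] proved $k\le (n-2)/2$, and Ionescu–Russo [IR2] proved $k\le (n+2)/3$. The latter authors note that $k\le4$ in all known examples. To my knowledge no bound independent of $n$ was known.

**Theorem B.** *A smooth projective variety of dual defect $k\ge5$ is a scroll, with fibres $\mathbb P^{(n+k)/2}$.*

This is sharp, since $S_{10}$ has defect $4$.

### The secant defect

Put $\delta=2n+1-\dim\operatorname{Sec}X$. A smooth nondegenerate $X$ is an *LQEL manifold* if two general points lie on a $\delta$-dimensional quadric contained in $X$. A conjecture of Ionescu and Russo [IR1, IR2] predicts that $\delta\le 8$ unless $X$ is a quadric. The previous restrictions depend on $n$: Russo [Ru] proved that $2^{\lfloor(\delta-1)/2\rfloor}$ divides $n-\delta$ (see also Nash [Na]), and Fu [Fu] proved $\delta\le(n+8)/3$ for non-quadrics.

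**Theorem C.** *An LQEL manifold other than a quadric has $\delta\le 8$. If $\delta\in\{7,8\}$, then $n=\delta+8$.*

The Cayley plane and its general hyperplane section realize these two cases. Theorem C answers, for LQEL manifolds, the question of Lazarsfeld and Van de Ven [LV] whether $\delta>8$ can occur when $\operatorname{Sec}X\neq\mathbb P^N$. We make no claim about their question for arbitrary manifolds.

### The method

The strategy has a parallel in the work of Occhetta, Romano, Solá Conde and Wiśniewski on contact manifolds [ORSW]. They downgrade a torus action to rank two. They then use the contact form, which matches the weights in pairs with a fixed sum, to determine normal data along distinguished subvarieties. Finally they compare these data in equivariant K-theory.

No torus acts on our $X$, but the conormal variety of $X$ is Legendrian in the contact manifold $\mathbb P(T^*\mathbb P^N)$, and the contact pairing appears as the Hessian of a tangent hyperplane. We downgrade the $c$-dimensional space of Hessians at a general point to a two-dimensional subspace. Its kernels form a $\mathbb P^{k-1}$-bundle $Z\to\mathbb P^1$, whose fibre class $t$ plays the role of the equivariant parameter. On $Z$, the pairing matches Chern roots in pairs with sum $t$. This gives the identity (2) below, which is incompatible with the Barth–Larsen theorem.

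Working over a pencil lets us ignore the singularities of $X^*$. When $X^*$ is smooth, a related Chern character computation on the whole conormal variety appears in [Fe]. The pairing along a single contact locus is due to Ein [E1]. The incidence between lines and tangent hyperplanes is also used in [IR2].

## 2. Results used

Projective bundles parametrize lines. We write $h$ for the hyperplane class, and $\widehat T_M$ for the bundle of tangent spaces to the affine cone over a smooth projective variety $M$.

**(F1) Barth–Larsen** [La]. If $M^m\subset\mathbb P^N$ is smooth, then $H^j(\mathbb P^N,\mathbb Z)\to H^j(M,\mathbb Z)$ is an isomorphism for $j\le 2m-N$. If $2m-N\ge2$, then $\operatorname{Pic}M=\mathbb Zh$.

**(F2) Zak** [Za]. If $M^m\subsetneq\mathbb P^N$ is smooth and nondegenerate, then its Gauss map is finite and its dual defect is at most $N-m-1$. If $3m>2(N-1)$, it is linearly normal.

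**(F3) Contact loci** [E1, Te]. Let
$$W=\{(x,\xi): \text{the hyperplane }\xi\text{ is tangent to }X\text{ at }x\}.$$
The projection $\pi:W\to X$ is a $\mathbb P^{c-1}$-bundle. Let $\gamma:W\to X^*$ be the other projection, and put $C_\xi=\pi(\gamma^{-1}(\xi))$. For $(x,\xi)\in W$, let $Q_\xi$ be the Hessian on $T_xX$ of a local equation of $X\cap\xi$. It depends linearly on the equation of $\xi$. For general $(x,\xi)$, the locus $C_\xi$ is a linear $\mathbb P^k$ and $\ker Q_\xi=T_xC_\xi$.

**(F4) Lines** ([E1, Theorem 2.4], [Hw]; see [IR2, Theorem 2.1 and Proposition 3.1]). Suppose $X$ is nonlinear, $k>0$ and $\operatorname{Pic}X=\mathbb Zh$. Then $n-k=2\lambda$ for an integer $\lambda\ge1$, and $-K_X=(\lambda+k+1)h$. Every line $\ell\subset X$ through a general point $x$ is free, meaning that $T_X|_\ell$ is globally generated. These lines form a smooth, irreducible, nondegenerate variety $L\subset\mathbb P(T_xX)$ of dimension $\lambda+k-1$.

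**(F5) Reduction to Picard number one** ([BFS, Theorem 1.2], [E2, Theorem 1.7]; see [IR2, §3]). If $k>0$, there is a Mori contraction $X\to B$ whose general fibre $X'$ has $\operatorname{Pic}X'=\mathbb Zh$ and dual defect $k+\dim B$. If $X'$ is linear, then $X$ is a scroll with fibres $\mathbb P^{(n+k)/2}$.

Two further results, of Biran–Jerby and of Russo, are stated where they are used.

## 3. Downgrading to a pencil

In this section $X\subsetneq\mathbb P^N$ is smooth and nondegenerate, $k>0$, and $\operatorname{Pic}X=\mathbb Zh$. By (F2), $c\ge2$.

Fix a general point $x\in X$. Put $T=T_xX$, let $L\subset\mathbb P(T)$ be as in (F4), and let $\eta$ be its hyperplane class. The bundle
$$F=(T\otimes\mathcal O_L)/\widehat T_L=N_{L/\mathbb P(T)}(-1)$$
has rank $\lambda$. Its determinant is the pullback of the Plücker line bundle under the Gauss map of $L$. By (F2) and (F4),
$$\det F\ \text{ is ample.}\tag{1}$$

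**Lemma 3.1.** *Let $\xi$ be tangent to $X$ at $x$. Let $[v]\in L$, with corresponding line $\ell$. Then $Q_\xi(v,\cdot)$ vanishes on $\widehat T_{L,v}$. If it vanishes on all of $T$, then $\ell\subset C_\xi$.*

*Proof.* Let $f\in H^0(\mathcal O_X(1))$ define $\xi$. Every line of $X$ through $x$ lies in the embedded tangent space at $x$, so $f$ vanishes on it. Thus the quadratic form $Q_\xi$ vanishes on the cone over $L$. Differentiating gives the first assertion.

Since $f|_\ell=0$, the differential $df$ is a well-defined section of $\Omega_X(1)|_\ell$. It vanishes at $x$, and its derivative there in the direction $v$ is $Q_\xi(v,\cdot)$. Since $\ell$ is free, $\Omega_X(1)|_\ell$ is a sum of line bundles of degree at most $1$. A section with a double zero therefore vanishes identically. In that case $\xi$ is tangent to $X$ along $\ell$. ∎

**Lemma 3.2.** *The closed set $J=\{w\in W:\dim_w\gamma^{-1}(\gamma(w))>k\}$ has codimension at least $2$ in $W$.*

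*Proof.* Put $t=\gamma^*c_1(\mathcal O(1))$ and $e=\dim X^*$, so that $\dim W=e+k$. Divisor classes on $W$ are generated by $h$ and $t$.

Suppose that a component $D$ of $J$ is a divisor. It misses the general fibre of $\gamma$, so it has degree zero on a line in that fibre. Hence $D\equiv bt$, and $b\neq0$ because $D$ is effective and nonzero. It follows that
$$D\cdot t^{e-1}h^k=b\deg X^*\ne0 .$$

On the other hand, a general $w\in D$ lies on no other component of $J$. Some fibre of $\gamma$ has a component of dimension greater than $k$ through $w$. That component lies in $J$, and hence in $D$. Thus
$$\dim\gamma(D)\le (e+k-1)-(k+1)=e-2.$$
This gives $D\cdot t^{e-1}=0$, a contradiction. ∎

Since $x$ is general, $J$ has codimension at least $2$ in $\pi^{-1}(x)=\mathbb P^{c-1}$. Choose a general line $P\subset\pi^{-1}(x)$. It misses $J$, and its general point has the properties in (F3). Write $t=c_1(\mathcal O_P(1))$, so that $t^2=0$.

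The Hessians define a map $T\otimes\mathcal O_P\to T^*\otimes\mathcal O_P(1)$. Let $K$ be its kernel. It is a saturated subsheaf on a smooth curve, so it is a subbundle of $T\otimes\mathcal O_P$, of rank $k$.

**Proposition 3.3.** *The variety $Z=\mathbb P(K)$ lies in $L\times P$. On $Z$ there is an isomorphism*
$$\widehat T_L/K\;\cong\;F^*\otimes\mathcal O_P(1).$$
*Consequently*
$$2\operatorname{ch}_2(F)=c_1(F)\,t\qquad\text{in }H^4(Z,\mathbb Q).\tag{2}$$

*Proof.* By Lemma 3.1, the rule $(v,\xi)\mapsto Q_\xi(v,\cdot)$ defines a section of the rank $\lambda$ bundle $F^*(\eta+t)$ on $L\times P$. Let $Z'$ be its zero scheme. Every component of $Z'$ has dimension at least
$$(\lambda+k-1)+1-\lambda=k.$$

For any $\xi\in P$, Lemma 3.1 shows that the lines parametrized by the fibre $Z'_\xi$ lie in $C_\xi$. They all pass through $x$, and $\dim_xC_\xi\le k$ because $P\cap J=\emptyset$. Hence $\dim Z'_\xi\le k-1$ for *every* $\xi\in P$. So each component of $Z'$ has dimension $k$ and dominates $P$. In particular the section is regular, and $Z'$ is Cohen–Macaulay.

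Since $F^*$ is a subbundle of $T^*\otimes\mathcal O_L$, the scheme $Z'$ is cut out in $L\times P$ by the equations $Q_\xi(v,\cdot)=0$. For general $\xi$, the linear space $\mathbb P(\ker Q_\xi)$ lies in $L$, by (F3). Thus $Z'$ and $\mathbb P(K)$ agree as schemes over a dense open subset of $P$.

It follows that $Z'$ is irreducible and generically reduced. Being Cohen–Macaulay, it is reduced. Therefore $Z'=Z$, and
$$N_{Z/L\times P}\cong F^*(\eta+t)|_Z.$$

Both $Z$ and $L\times P$ are smooth over $P$. Their relative tangent bundles are $(K/\mathcal O(-\eta))(\eta)$ and $(\widehat T_L/\mathcal O(-\eta))(\eta)$. So the same normal bundle equals $(\widehat T_L/K)(\eta)$. This proves the isomorphism.

The filtration $K\subset\widehat T_L\subset T\otimes\mathcal O_Z$ now gives
$$\operatorname{ch}(K)+\operatorname{ch}(F^*)e^{t}+\operatorname{ch}(F)=n .$$
We have $t^2=0$, and $\operatorname{ch}_2(K)=0$ because $K$ comes from a curve. The part of this equation in $H^4$ is (2). ∎

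As a check, take $X=S_{10}$. Then $L=\mathrm{Gr}(2,5)$, $c_1(F)=2\eta$ and $\operatorname{ch}_2(F)=\sigma_{1,1}$, and $Z$ maps birationally onto a Schubert variety of class $\sigma_2$. Both sides of (2) have degree $2$ against $\eta^2$.

**Proposition 3.4.** *If $k\ge3$, then $\operatorname{ch}_2(F)\notin\mathbb Q\eta^2$ in $H^4(L,\mathbb Q)$.*

*Proof.* Suppose $\operatorname{ch}_2(F)=a\eta^2$. Multiply (2) by $\eta^{k-3}t$ and integrate over $Z$. Since $\int_Z\eta^{k-1}t=1$ and $t^2=0$, we get $a=0$.

Now multiply (2) by $\eta^{k-2}$. We obtain $\int_Zc_1(F)\,\eta^{k-2}t=0$. This number is the degree of $\det F$ on a line in $\mathbb P(K_\xi)\subset L$, which is positive by (1). This is a contradiction. ∎

**Proposition 3.5.** *If $k\ge3$, then $H^4(X,\mathbb Q)\neq\mathbb Qh^2$ or $H^6(X,\mathbb Q)\neq\mathbb Qh^3$.*

*Proof.* We use a standard Grothendieck–Riemann–Roch computation; compare [AC]. Let $\rho:U\to L$ be the family of lines through $x$. Let $g:U\to X$ be the evaluation map, and let $S\subset U$ be the section contracted to $x$.

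The variety $U$ is the projectivization of an extension of $\mathcal O(-\eta)$ by $\mathcal O$. Omitting pullbacks, we have
$$[S]=h-\eta,\qquad c_1(T_\rho)=2h-\eta,\qquad \rho_*(h^j)=\eta^{j-1}\quad(j\ge1).$$
Put $\mathcal N=g^*T_X/T_\rho$. Since the lines are free, $T_L=\rho_*\mathcal N(-S)$ and $R^1\rho_*\mathcal N(-S)=0$. Hence
$$\operatorname{ch}(T_L)=\rho_*\Big(\big(g^*\operatorname{ch}(T_X)-e^{2h-\eta}\big)\,e^{\eta-h}\operatorname{td}(T_\rho)\Big).$$

The classes $\operatorname{ch}_1(T_L)$ and $\operatorname{ch}_2(T_L)$ involve only $\operatorname{ch}_j(T_X)$ for $j\le3$. If the proposition failed, each of the latter would be a multiple of $h^j$. Then $\operatorname{ch}_1(T_L)\in\mathbb Q\eta$ and $\operatorname{ch}_2(T_L)\in\mathbb Q\eta^2$. Since
$$\operatorname{ch}(F)=n-e^{-\eta}\big(1+\operatorname{ch}(T_L)\big),$$
this contradicts Proposition 3.4. ∎

## 4. Proof of Theorem B

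First let $X$ be as in Section 3. For the smooth variety $L\subset\mathbb P^{n-1}$ we have
$$2\dim L-(n-1)=k-1.$$
If $k\ge5$, then (F1) gives $H^4(L,\mathbb Q)=\mathbb Q\eta^2$, contrary to Proposition 3.4. So $k\le 4$.

Now let $X$ be any smooth variety with $k>0$, and take the contraction $X\to B$ of (F5). If its general fibre $X'$ is nonlinear, apply the previous paragraph to $X'$ in its span. This gives
$$k+\dim B\le4 .$$
So if $k\ge5$, then $X'$ is linear, and $X$ is a scroll by (F5). ∎

## 5. Proof of Theorem A

Replacing $\mathbb P^N$ by the span of $X$ preserves the inequality $n>2c$, so we assume that $X$ is nondegenerate. Suppose that $k>0$. By (F1), $\operatorname{Pic}X=\mathbb Zh$. By (F2), $c\ge k+1$. Write $n=2\lambda+k$ and $d=\deg X$.

### Step 1: $k\geq 3$

This step is due to Fedorov [Fe]. We reproduce his argument so that the proof rests only on published results.

Let $Y$ be a smooth hyperplane section of $X$. The Fano indices are $i(X)=\lambda+k+1$ and $i(Y)=\lambda+k$. Since $k>0$ and $b_2(X)=1$, Biran and Jerby [BJ, Theorem A and Corollary B] give the following.

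* The class $h$ is invertible in the integral small quantum cohomology ring
$$QH^*(Y)=\big(H^*(Y,\mathbb Z)/\text{torsion}\big)\otimes\mathbb Z[q^{\pm1}],\qquad \deg q=2i(Y).$$
* For $M=X$ and $M=Y$, the sums $\tilde b_j(M)=\sum_{s\in\mathbb Z}b_{j+2s\,i(M)}(M)$ satisfy $\tilde b_{j+2}(M)=\tilde b_j(M)$.

For both varieties, $\dim M-i(M)=\lambda-1$. Poincaré duality therefore gives
$$\tilde b_{\lambda-1}=2b_{\lambda-1},\qquad \tilde b_{\lambda}=b_\lambda+b_{\lambda-2}.$$
The inequalities $n>2c$ and $1\le k\le c-1$ imply $2\le\lambda\le n-c-1$. So (F1) computes these Betti numbers for both $X$ and $Y$. We obtain $\tilde b_j=2$ for even $j$ and $\tilde b_j=0$ for odd $j$. Hence the topological Euler characteristics are $\chi(M)=2i(M)$, and
$$\chi(X)-\chi(Y)=2.\tag{3}$$

For the rest of this step we work modulo torsion. For $0\le j\le\lambda-1$, the group
$$QH^{2j}(Y)=H^{2j}(Y)\oplus q^{-1}H^{2j+2i(Y)}(Y)$$
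has rank $2$. Both summands are nonzero, so each has rank one.

Since $j<i(Y)$, the $j$-th quantum power of $h$ equals the ordinary power $h^j$. It is the image of the indivisible element $1$ under an isomorphism $QH^0(Y)\to QH^{2j}(Y)$. So $h^j$ generates $H^{2j}(Y)$. By the Lefschetz hyperplane theorem,
$$H^{2j}(X)=\mathbb Zh^j\qquad\text{for } j\le\lambda-1.$$

Suppose $c\le\lambda$. Then $c_j(N_{X/\mathbb P^N})\in\mathbb Zh^j$ for $j<c$. The self-intersection formula gives $c_c(N_{X/\mathbb P^N})=dh^c$. Hence the Chern classes of $T_X$ and $T_Y$ lie in $\mathbb Z[h]$, and $d$ divides both $\chi(X)$ and $\chi(Y)$. By (3), $d$ divides $2$. This is impossible, since $d\ge c+1\ge3$.

Thus $\lambda\le c-1$, and $k=n-2\lambda\ge n-2c+2\ge3$.

### Step 2: reduction to one case

If $n-c\ge6$, then (F1) gives $H^4(X,\mathbb Q)=\mathbb Qh^2$ and $H^6(X,\mathbb Q)=\mathbb Qh^3$. This contradicts Proposition 3.5.

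Otherwise
$$5\ge n-c\ge c+1\ge k+2\ge5,$$
so $(n,c,k)=(9,4,3)$.

### Step 3: the case $(9,4,3)$

This case is also excluded in [Fe]; here is a direct argument. We have $-K_X=7h$. Write $\chi(\mathcal O_X(m))$ as a polynomial in $u=m+\frac72$. It is odd by Serre duality, and it vanishes for $m=-1,\dots,-6$ by Kodaira vanishing. Hence, for some $\beta\in\mathbb Q$,
$$\chi(\mathcal O_X(m))=\frac d{9!}\,u\Big(u^2-\frac14\Big)\Big(u^2-\frac94\Big)\Big(u^2-\frac{25}4\Big)(u^2-\beta).$$

The equality $\chi(\mathcal O_X)=1$ gives $\beta=\frac{49}4-\frac{144}d$. It follows that $h^0(\mathcal O_X(1))=9+d/2$. By (F2), $X\subset\mathbb P^{13}$ is linearly normal, so $d=10$.

By (F1), $c_1(X)^2-2c_2(X)=p\,h^2$ for an integer $p$. Riemann–Roch says that the coefficient of $u^7$ is $-pd/(24\cdot7!)$. Comparing coefficients gives
$$p=\frac13\Big(\frac{35}4+\beta\Big)=7-\frac{48}d .$$
This is not an integer for $d=10$. The contradiction proves Theorem A. ∎

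## 6. Proof of Theorem C

An LQEL hypersurface has $\delta=n$ and is a quadric. So assume that $c\ge2$ and $\delta\ge7$. Let $x\in X$ be general, put $T=T_xX$, and let $Y\subset\mathbb P(T)$ be the variety of lines through $x$. Put
$$s=\delta-2,\qquad r=(n-\delta)/2,$$
so that $\dim T=2r+s+2$. Russo [Ru, Theorem 2.3] proves the following.

* The variety $Y$ is smooth, irreducible and nondegenerate, of dimension $r+s$.
* For general $p\in\mathbb P(T)$, the secant lines of $Y$ through $p$ sweep out a linear space $\Pi_p=\mathbb P^{s+1}$. It meets $Y$ in a smooth quadric $\Sigma_p$ of dimension $s$.
* The second fundamental form gives a $c$-dimensional vector space of quadrics containing $Y$.

These quadrics are irreducible because $Y$ is irreducible and nondegenerate. Since $c\geq 2$, their base locus has codimension at least $2$. In particular $r\ge1$.

We must show that $r=4$ and $s\le 6$. Again we restrict to a line and split a vector bundle into two halves that determine each other. On a single entry locus, a K-theoretic relation of this kind was used by Nash [Na].

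### Step 1: a family of quadrics over a line

The rational map $p\mapsto\Pi_p$ to the Grassmannian is regular outside a set of codimension at least $2$. Choose a general line $\Gamma\subset\mathbb P(T)$, missing both this set and the base locus above.

Let $\mathcal U\subset T\otimes\mathcal O_\Gamma$ be the subbundle with $\mathbb P(\mathcal U_p)=\Pi_p$. By continuity $p\in\Pi_p$ for every $p\in\Gamma$. The quotient $\mathcal G=(T\otimes\mathcal O_\Gamma)/\mathcal U$ has rank $2r$. On $\mathcal P=\mathbb P(\mathcal U)$, let $t$ be the fibre class, let $h$ be the pullback of the hyperplane class of $\mathbb P(T)$, and put $u=h-t$.

For a quadric $q\supset Y$ with $q(p)\ne0$, consider $q|_{\Pi_p}/q(p)$. For general $p$ it is the equation of $\Sigma_p$ normalized at $p$, so it does not depend on $q$. These expressions therefore glue to a section $\mathfrak q\in H^0(\mathcal P,\mathcal O(2u))$, equal to $1$ at the point $p$ of each fibre $\Pi_p$.

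The zero divisor $\mathcal Q$ of $\mathfrak q$ contains no fibre of $\mathcal P$, and its general fibre is $\Sigma_p$. So $\mathcal Q$ is integral of dimension $s+1$, and it has a natural map $g:\mathcal Q\to Y$.

Near each fibre of $\mathcal P$, some quadric containing $Y$ pulls back to a local equation of $\mathcal Q$. Hence $\mathcal Q$ is the scheme-theoretic preimage of $Y$. The conormal map $g^*N^*_{Y/\mathbb P(T)}\to\mathcal O_{\mathcal Q}(-2u)$ is therefore surjective.

Put $E=N_{Y/\mathbb P(T)}(-1)=(T\otimes\mathcal O_Y)/\widehat T_Y$, a bundle of rank $r+1$. Dualizing and twisting gives an exact sequence of vector bundles on $\mathcal Q$:
$$0\to\mathcal O(h-2t)\to g^*E\to\mathcal C\to0,\qquad\operatorname{rk}\mathcal C=r.\tag{4}$$
The natural map $T_{\mathcal P}|_{\mathcal Q}\to g^*N_{Y/\mathbb P(T)}$ factors through the normal bundle of $\mathcal Q$. Applied to vertical tangent vectors, this shows that $\mathcal U\to g^*E$ has image in $\mathcal O(h-2t)$. Thus $\mathcal C$ is a quotient of $\mathcal G|_{\mathcal Q}$.

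### Step 2: the two halves of $\mathcal G$

For general $p$ and general $p'\in\Pi_p$, the lines through $p'$ in $\Pi_p$ are secant to $\Sigma_p$. Hence $\Pi_{p'}=\Pi_p$. So the differential of $p\mapsto\Pi_p$ kills $T_p\Pi_p$, at general points and hence wherever it is defined. It induces a map $\mathcal G\otimes\mathcal O_\Gamma(1)\to\mathcal Hom(\mathcal U,\mathcal G)$. Evaluating on the tautological line bundle gives a map on $\mathcal P$,
$$A:\mathcal G(-u)\to\mathcal G.$$
Concretely, let $p(z)$ be an arc in $T\setminus\{0\}$ and let $y(z)$ be an arc in the cone over $\Pi_{p(z)}$. Then $A(y(0))$ sends the class of $p'(0)$ to the class of $y'(0)$. Taking $y=p$ shows that $A(p)$ is the identity.

Let $p$ be general and $y\in\Sigma_p$. The quadrics $\Sigma_p$ form a smooth family near $p$, so we can choose $y(z)$ in the cone over $\Sigma_{p(z)}\subset Y$. Therefore
$$\operatorname{im}A(y)\subset(\widehat T_{Y,y}+\mathcal U_p)/\mathcal U_p .\tag{5}$$
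The intersection $\widehat T_{Y,y}\cap\mathcal U_p$ contains $\widehat T_{\Sigma_p,y}$. So the right side of (5) has dimension at most $(r+s+1)-(s+1)=r$.

Thus $A$ has corank at least $r$ along $\mathcal Q$, and $\mathfrak q^r$ divides $\det A$. Both are sections of $\mathcal O(2ru)$ equal to $1$ at $p$, so $\det A=\mathfrak q^r$. At the generic point of $\mathcal Q$, the Smith normal form of $A$ therefore has $r$ entries $1$ and $r$ entries $\mathfrak q$.

It follows that $A'=\mathfrak qA^{-1}$ is regular on the smooth variety $\mathcal P$. Since $AA'=A'A=\mathfrak q$, the restrictions of $A$ and $A'$ to $\mathcal Q$ form an exact periodic complex, as for any matrix factorization [Ei]. Writing $\mathcal C'=\operatorname{coker}(A|_{\mathcal Q})$, we obtain an exact sequence on $\mathcal Q$:
$$0\to\mathcal C'(-2u)\to\mathcal G(-u)\to\mathcal G\to\mathcal C'\to0 .$$
In particular $\mathcal C'$ is torsion-free of rank $r$.

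By (5), the surjection $\mathcal G\to\mathcal C$ kills the image of $A$ generically, and hence everywhere. It induces a surjection $\mathcal C'\to\mathcal C$ of torsion-free sheaves of equal rank, which must be an isomorphism. Consequently, in $H^*(\mathcal Q,\mathbb Q)$,
$$\operatorname{ch}(\mathcal C)(1-e^{-2u})=\operatorname{ch}(\mathcal G)(1-e^{-u}).$$
Write $\operatorname{ch}(\mathcal G)=2r+\alpha t$. Dividing by the invertible class $(1-e^{-2u})/u$ and expanding $1/(1+e^{-u})$ gives
$$u\cdot\Big(\operatorname{ch}(\mathcal C)-(2r+\alpha t)\Big(\frac12+\frac u4-\frac{u^3}{48}+\cdots\Big)\Big)=0.\tag{6}$$

### Step 3: comparison with Barth–Larsen

We have $t^2=0$ and $\int_{\mathcal Q}h^st=2$. So $h^j$ and $h^{j-1}t$ are linearly independent for $1\le j\le s$. For $j<s$, multiplication by $u$ is injective on their span.

Suppose $2\le 2j\le s-1$. Then (F1) gives $\operatorname{ch}_j(E)=e_jh^j$ for some $e_j\in\mathbb Q$. By (4),
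$$\operatorname{ch}_j(\mathcal C)=e_jh^j-\frac{(h-2t)^j}{j!}.$$
We may therefore cancel $u$ in the corresponding degree of (6), and compare the coefficients of $h^{j-1}t$. For $j=1,2,3$ this gives, respectively,
$$2=\frac{\alpha-r}2,\qquad 2=\frac\alpha4,\qquad 1=\frac r8 .$$

The first two equations hold because $s\ge5$. They give $r=4$, that is, $n=\delta+8$. If $s\ge7$, the third equation also holds and gives $r=8$, a contradiction. Hence $s\le6$ and $\delta\le8$. ∎

## References

[AC] C. Araujo, A.-M. Castravet, *Polarized minimal families of rational curves and higher Fano manifolds*, Amer. J. Math. 134 (2012).

[BFS] M. Beltrametti, M. L. Fania, A. Sommese, *On the discriminant variety of a projective manifold*, Forum Math. 4 (1992), 529–547.

[BJ] P. Biran, Y. Jerby, *The symplectic topology of projective manifolds with small dual*, Int. Math. Res. Not. (2013); arXiv:1107.0174.

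[E1] L. Ein, *Varieties with small dual varieties, I*, Invent. Math. 86 (1986).

[E2] L. Ein, *Varieties with small dual varieties, II*, Duke Math. J. 52 (1985).

[Ei] D. Eisenbud, *Homological algebra on a complete intersection, with an application to group representations*, Trans. Amer. Math. Soc. 260 (1980).

[Fe] T. Fedorov, *On dual varieties of smooth projective varieties* (also titled *On smooth projective varieties with positive duality defect*), arXiv:2611.34498.

[Fu] B. Fu, *Inductive characterizations of hyperquadrics*, Math. Ann. 340 (2008).

[Hw] J.-M. Hwang, *Geometry of minimal rational curves on Fano manifolds*, ICTP Lecture Notes 6 (2001).

[IR1] P. Ionescu, F. Russo, *Varieties with quadratic entry locus, II*, Compos. Math. 144 (2008), 949–962.

[IR2] P. Ionescu, F. Russo, *On dual defective manifolds*, Math. Res. Lett. 21 (2014), 1137–1154; numbering as in arXiv:1209.2049.

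[Jo] G. Jorgenson, *Linear recurrence sequences and the duality defect conjecture*, arXiv:1801.05556.

[La] M. E. Larsen, *On the topology of complex projective manifolds*, Invent. Math. 19 (1973).

[LV] R. Lazarsfeld, A. Van de Ven, *Topics in the Geometry of Projective Space*, DMV Seminar 4, Birkhäuser, 1984.

[Na] O. Nash, *K-theory, LQEL manifolds and Severi varieties*, Geom. Topol. 18 (2014).

[ORSW] G. Occhetta, E. A. Romano, L. E. Solá Conde, J. A. Wiśniewski, *High rank torus actions on contact manifolds*, arXiv:2004.05971.

[Ru] F. Russo, *Varieties with quadratic entry locus, I*, Math. Ann. 344 (2009), 597–617.

[Te] E. Tevelev, *Projectively dual varieties*, J. Math. Sci. 117 (2003); arXiv:math/0112028.

[Za] F. L. Zak, *Tangents and Secants of Algebraic Varieties*, Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.
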